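\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Br}{Br}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Fr}[1]{\lVert #1\rVert_{\mathrm{Fr}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
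\newcommand{\cQ}{\mathcal Q}

\title{Planted problems are hard for convex relaxations\\ with exponentially many constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lower bounds for the sum-of-squares hierarchy (SoS) are the main evidence that planted problems resist convex programming. They do not apply to a relaxation with few variables and exponentially many constraints, which an algorithm can solve by generating only the constraints it needs. Lower bounds on the size of semidefinite programs do not apply either: for perfect matching, such a relaxation is exact while every exact semidefinite program is exponentially large.

We prove that this extra power does not help with planted clique. Consider any relaxation in which the number of variables and the order of each linear matrix inequality are $n^{o(\log n/\log\log n)}$. With $2^{n^{\e}}$ inequalities it cannot rule out a clique of size $n^{1/2-\e}$ in $G(n,1/2)$. Even with $2^{n^{2-\e}}$ inequalities it cannot rule out a clique of size $n^{\e/60}$. The exponent $2$ is optimal. For dense subgraphs and sparse PCA with small support, the bound on the dimension becomes exponential, and is tight up to a logarithmic factor in the exponent.

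The same argument gives lower bounds for branch-and-bound with arbitrary semidefinite relaxations at the leaves, and for a class of SoS proofs of unbounded degree.
\end{abstract}

\tableofcontents

\section{Introduction}

Much of what we believe about the complexity of planted problems rests on lower bounds for convex relaxations. Barak et al.\ \cite{BHK16} showed that SoS of degree $o(\log n)$ cannot rule out a clique of size $n^{1/2-\e}$ in a random graph. Hopkins, Kothari, Potechin, Raghavendra, Schramm and Steurer \cite{HKP17} showed that, on noise-robust planted problems, SoS is matched by the eigenvalues of low-degree matrix polynomials, and gave exponential SoS lower bounds for tensor and sparse PCA. One reason to take such results as evidence of hardness is that, for constraint satisfaction problems, SoS is as strong as any semidefinite program (SDP) of polynomial size \cite{LRS15}.

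However, an efficient convex program need not be small. The ellipsoid method optimizes over exponentially many constraints if it can find a violated one \cite{GLS81}. Cutting-plane and branch-and-bound solvers likewise build their relaxation after seeing the instance. This freedom can be decisive. Edmonds' linear program for perfect matching has $\binom n2$ variables and $2^{\Theta(n)}$ constraints, and is solvable in polynomial time \cite{Edm65,PR82}. Yet every exact linear \cite{Rot14} or semidefinite \cite{OAI26} formulation has exponential size. So even an optimal lower bound on the size of SDPs would leave open the following question.

\begin{center}
\emph{Can a convex relaxation with exponentially many constraints beat SoS on planted problems?}
\end{center}

We show that for planted clique, dense subgraphs and sparse PCA it cannot, in the ranges of parameters given below. The constraints are arbitrary valid ones. They need not have short proofs of validity, and they need not have an efficient separation oracle.

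\subsection{Planted clique and exponentially many constraints}

For a graph $G$ on $[n]$ and a $k$-set $S$, let $\val_G(S)$ be the number of edges minus the number of non-edges inside $S$. A $k$-clique has value $\binom k2$, and every other $k$-set has value at most $\binom k2-2$. A \emph{relaxation} represents each $k$-set by a point of $\R^m$, so that $\val_G$ is an affine function of that point. It then maximizes this function subject to $N$ linear matrix inequalities of order $r$ that all these points satisfy (Definition~\ref{def:relax}). A fixed level of SoS is a relaxation with $N=1$ and $m,r=n^{O(1)}$.

\begin{theorem}\label{thm:clique}
For every $\e\in(0,1]$ there is $c>0$ with the following property. Take any relaxation with $m,r\le n^{c\log n/\log\log n}$, and suppose that
\[
\text{(A)}\quad k\le n^{1/2-\e}\ \text{ and }\ N\le 2^{n^{\e}},\qquad\text{or}\qquad
\text{(B)}\quad k\le n^{\e/60}\ \text{ and }\ N\le 2^{n^{2-\e}}.
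\]
Then for $G\sim G(n,1/2)$ its value exceeds $\binom k2-1$ with probability $1-o(1)$.
\end{theorem}

Case (A) covers every clique size polynomially below the spectral threshold $\sqrt n$. Case (B) allows any family of constraints indexed by vertex sets, partitions, permutations, trees, or subgraphs with $n^{2-\e}/(2\log n)$ edges. For example, one may add to SoS all valid linear inequalities of these kinds at once.

Neither the bound on $N$ in (B) nor the bound on $m$ can be raised by much (Appendix~\ref{app:upper}). For $k\ge 8\log n$, a linear program with $O(n^2)$ variables and $2^{O(n^2\log^2 n/k^2)}$ constraints rules out $k$-cliques. For $k\ge C\log n$, so does a linear program of total size $n^{O(\log n)}$.

The proof has a short outline. A dual solution uses only $m+1$ of the constraints, so it is a positive semidefinite matrix $P(G)$ of huge order but small trace. We show that a noisy version of $P$ has a square root whose degree in the edges is about $\log N$. That degree is far too large for the usual low-degree method. But a monomial with $n^{2-\e}$ edges meets a small random set of vertices in a graph with a small vertex cover. On such monomials, a pseudo-calibrated functional agrees exactly with the true planted distribution, under which squares are nonnegative.

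\subsection{Exponential lower bounds for dense subgraphs and sparse PCA}

Now ask only for a proof that no $k$-set has edge density $(1+\beta)/2$. This is true with high probability once $\beta\gg\sqrt{\log n/k}$.

\begin{theorem}\label{thm:dense}
For every $\e\in(0,1]$ there is $c>0$ with the following property. Let $k\le n^{\e/60}$ and $1/k\le\beta\le1$. Every relaxation with $m,r\le n^{c/\beta^2}$ and $N\le2^{n^{2-\e}}$ has value greater than $\beta\binom k2-1$ with probability $1-o(1)$.
\end{theorem}

A linear program of size $n^{O(\log n/\beta^2)}$ does better, so the exponent is tight up to a factor $O(\log n)$.

If $A$ is the $\pm1$ adjacency matrix and $x$ is the indicator of $S$, then $\ip{x,Ax}=2\val_G(S)$. Hence Theorem~\ref{thm:dense} applies to every relaxation of the sparse PCA program of \cite{HKP17}, which maximizes $\ip{x,Ax}$ over $k$-sparse $x\in\{0,\pm1\}^n$. With $\lambda=\beta k$, certifying the bound $\lambda(k-1)-2$ requires dimension $n^{\Omega(k^2/\lambda^2)}$. Up to logarithmic factors in the exponent, this is the running time of the best known detection algorithm \cite{DKWB24}.

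\subsection{Branching, and SoS proofs of unbounded degree}

Both theorems follow from a statement about certificates assembled, after seeing $G$, from a large library. That statement has two further consequences.

\begin{theorem}[Informal]\label{thm:informal}
Let $k\le n^{\e/60}$ and $G\sim G(n,1/2)$. With high probability, each of the following proofs that $G$ has no $k$-clique has size $n^{\Omega(\log n/\log\log n)}$.
\begin{enumerate}
\item A branch-and-bound proof with arbitrary branching rules and arbitrary SDP relaxations at the leaves, if each leaf and its relaxation can be named with $n^{2-\e}$ bits.
\item An SoS proof of any degree in the literals $x_v$ and $1-x_v$, with polynomially bounded coefficients, if each square is $(\sum_{a\le w}m_ap_a)^2$ for arbitrary monomials $m_a$, polynomials $p_a$ of degree $o(\log n/\log\log n)$, and $w\le n^{1-\e}/2$.
\end{enumerate}
\end{theorem}

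\paragraph{What remains open.}
We expect the true threshold for $k\le n^{1/2-\e}$ to be $\log N\approx n^2/k^2$. Our two cases do not reach it. The factor $\log\log n$ is probably an artifact. We do not remove the bound on $w$, so the size of unrestricted SoS proofs with negative literals remains open. All our results concern refutation.

\subsection{Related work}

\paragraph{On lower bounds for planted problems.}
Pseudo-calibration is due to Barak et al.\ \cite{BHK16}, and our functional in case (A) is a version of theirs. Potechin and Rajendran \cite{PR22} gave full proofs of subexponential SoS lower bounds for the PCA problems of \cite{HKP17}. These works treat the SoS hierarchy, and for sparse PCA they allow larger supports than we do. We know of no earlier lower bound for these problems that allows exponentially many semidefinite constraints.

\paragraph{On proofs of unbounded degree.}
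The closest work is that of de Rezende, Potechin and Risse \cite{dRPR23}. They prove an $n^{\Omega(\log n)}$ bound for Sherali--Adams proofs with bounded coefficients when $k\le n^{1/66}$, and note that no nontrivial size bound is known for SoS. We take from them the idea of truncating pseudo-calibration by vertex cover number. Sherali--Adams is the case $w=1$, $\deg p_a=0$ of Theorem~\ref{thm:informal}, where their exponent is better than ours by the factor $\log\log n$. A restriction on the description length of lines, similar in spirit to ours, appears in recent lower bounds for tree-like semantic proof systems \cite{dREGR26}.

\paragraph{On lower bounds for general SDPs.}
The plan of finding a low-degree square root and then restricting at random is due to Lee, Raghavendra and Steurer \cite{LRS15}. Kothari and Lin \cite{KL26} recently obtained exponential SDP lower bounds for constraint satisfaction by passing to a noisy version of a positive semidefinite matrix function. Theorem~\ref{thm:root} belongs to the same line of ideas. We prove it from scratch, by a two-point inequality and induction, in the style of matrix hypercontractivity \cite{BRW08}. The rescaling in Appendix~\ref{app:weight} is in the spirit of \cite{BDP15}. Our addition is to separate two costs that SDP size merges: the number of constraints affects only the degree of the square root, while the dimension affects essentially only its norm.

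\subsection{Organization}

Section~\ref{sec:setup} defines the model and states the main theorem. Section~\ref{sec:root} constructs low-degree square roots, and Section~\ref{sec:proof} proves the main theorem. Section~\ref{sec:apps} derives the results above.

\paragraph{Notation.}
Logarithms are base $2$, and $n$ is sufficiently large in terms of $\e$. For symmetric matrices, $\ip{A,B}=\Tr(AB)$. We write $G_{uv}\in\{0,1\}$ for the edge indicators and $\sigma_{uv}=2G_{uv}-1$. Throughout, $s=(s_1,\dots,s_k)$ is a uniformly random tuple of $k\ge 2$ distinct vertices and $S$ is its underlying set. Let $K=\binom{[k]}2$ be the set of pairs of positions. For $e=\{a,b\}\in K$, put $s_e=\{s_a,s_b\}$. For a set of pairs $H$, let $V(H)$ be the set of their endpoints.

\section{Relaxations and Libraries}\label{sec:setup}

\subsubsection*{Relaxations}

\begin{definition}\label{def:relax}
Let $\cC$ be a nonempty family of $k$-sets, by default all of them. A \emph{relaxation} of $\cC$ consists of
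\begin{itemize}
\item a point $y(S)\in\R^m$ for each $S\in\cC$;
\item affine functions $f_{uv}$ on $\R^m$ with $f_{uv}(y(S))=\one[\{u,v\}\subseteq S]$;
\item affine maps $A_1,\dots,A_N$ from $\R^m$ to symmetric matrices of order at most $r$, with $A_i(y(S))\succeq0$ for all $i$ and all $S\in\cC$.
\end{itemize}
Its \emph{value} on $G$ is $\sup\{\sum_{u<v}\sigma_{uv}f_{uv}(y): A_i(y)\succeq0\text{ for all }i\}$.
\end{definition}

\subsubsection*{Libraries and Certificates}

\begin{definition}
A \emph{library} is a set $\cQ$ of maps from $k$-sets to positive semidefinite matrices, each map of a fixed order. A \emph{certificate} that $\val_G\le\tau$ is an identity
\[
\tau-\val_G(S)=\sum_{Q\in\cQ'}\ip{P_Q,Q(S)}\qquad\text{for all $k$-sets }S,
\]
where $\cQ'\subseteq\cQ$ and $P_Q\succeq0$. Its \emph{size} is the sum of the orders of the maps in $\cQ'$.
\end{definition}

The library is fixed in advance, while $\cQ'$ and the $P_Q$ depend arbitrarily on $G$. There is no bound on the entries of the $P_Q$. By Lemma~\ref{lem:dual}, a relaxation of value at most $\tau$ gives a certificate of size at most $(m+1)r$ from a library of $N+1$ maps.

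\subsubsection*{Parameters}

Fix $\e\in(0,1]$. We work in one of two regimes, where $\ell$ bounds the logarithm of the size of the library:
\begin{align*}
\text{(A)}\qquad&\beta=1,& k&\le n^{1/2-\e},&\ell&=n^{\e};\\
\text{(B)}\qquad&1/k\le\beta\le1,& k&\le n^{\e/60},&\ell&=n^{2-\e}.
\end{align*}
In both, put $L=4\ell$ and
\[
q=\lceil4\log n\rceil,\qquad\gamma=\frac1{8q},\qquad\Theta=1+\frac{\beta^2}\gamma,\qquad
j=\Big\lfloor\frac{\e\log n}{400\log\Theta}\Big\rfloor,\qquad\Delta=\Theta^{4j}\le n^{\e/100}.
\]
The two error parameters are
\[
\delta=n^{-\e j/15},\qquad\eta=\frac{3k^2\Delta^3}{\beta n}.
\]
Our lower bounds will have the form $n^{c_0d}$, where
\[
d=\frac{\log n}{\log(1+\beta^2\log n)},\qquad c_0=\frac{\e^2}{10^6}.
\]
Note that $d\ge\log n/\log(1+\log n)\to\infty$ and $d\ge(\ln2)/\beta^2$. Since $1/\gamma\le40\log n$, Bernoulli's inequality gives $\log\Theta\le40\log(1+\beta^2\log n)$. Hence $\e d/20000\le j\le d$. Also $d\le\log n$ in regime (A) and $d\le k^2\log n$ in regime (B). It follows that
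\begin{equation}\label{eq:params}
\delta\le n^{-3c_0d},\qquad d\log n\le\ell,\qquad\eta=o(1),\qquad\text{and in regime (B),}\quad k^2\eta=o(1).
\end{equation}

\subsubsection*{Main Theorem}

\begin{definition}
A function $g(s,G)$ is a \emph{positive form of weight $R$} if $g(s,G)=\ip{P(G),Q(s)}$ for matrices of order at most $2^L$ that satisfy, for all $G$ and $s$,
\[
P(G)\succeq0,\qquad\Tr P(G)\le R,\qquad0\preceq Q(s)\preceq\Id.
\]
\end{definition}

\begin{theorem}\label{thm:main}
In each regime there is a linear functional $\pE$ on real functions of $(s,G)$ with the following properties.
\begin{enumerate}
\item \emph{Positivity.} If $g$ is a positive form of weight $R$, then $\pE g\ge-\delta R$.
\item \emph{Non-edges.} Let $\beta=1$ and $e\in K$. If $g$ is a positive form of weight $R$ that vanishes whenever $s_e$ is an edge of $G$, then $|\pE g|\le\delta R$.
\item \emph{Calibration.} For every function $h(G)$ with values in $[0,1]$ and every $e\in K$,
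\[
|\pE h-\E h|\le\eta,\qquad|\pE[h\,\sigma_{s_e}]-\beta\E h|\le\eta,
\]
where $\E$ is over $G\sim G(n,1/2)$.
\end{enumerate}
\end{theorem}

\section{Low-Degree Square Roots}\label{sec:root}

A positive semidefinite function of $G$ need not have a low-degree square root, so we first add noise. The noise must not destroy a planted clique. We therefore view $G$ as a sparse random graph $Y$ with further edges added.

Let $Y\sim G(n,\gamma)$. Independently for each pair, set $G_{uv}=1$ if $Y_{uv}=1$, and otherwise set $G_{uv}=0$ with probability $1/(2(1-\gamma))$. Then $G\sim G(n,1/2)$. Let $\chi(y)=(y-\gamma)/\sqrt{\gamma(1-\gamma)}$. For a set of pairs $\alpha$, let $\chi_\alpha(Y)=\prod_{uv\in\alpha}\chi(Y_{uv})$. These functions are orthonormal.

\begin{theorem}\label{thm:root}
Let $P(G)$ be positive semidefinite of order at most $2^L$, where $L\ge4$, and suppose $\Tr P(G)\le R$ for all $G$. There is a rectangular matrix function $B(Y)=\sum_\alpha B_\alpha\chi_\alpha(Y)$ with $\E[P(G)\mid Y]=B(Y)^\top B(Y)$ and
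\begin{equation}\label{eq:moments}
\sum_\alpha|\alpha|^v\,\Fr{B_\alpha}^2\le2R\,\big(8(L+v)\big)^v\qquad\text{for every integer }v\ge1.
\end{equation}
\end{theorem}

Put $p=1+1/q$. We use two standard facts about positive semidefinite matrices \cite{Car10}: the map $X\mapsto\Tr X^p$ is convex, and $X\preceq X'$ implies $X^{p-1}\preceq X'^{\,p-1}$. The heart of the proof is the case of one edge.

\begin{lemma}\label{lem:one}
Let $P_0,P_1\succeq0$. For $y\in\{0,1\}$, let $\bar P(y)=\E[P_{G_{uv}}\mid Y_{uv}=y]$. There is a $2\times2$ block matrix $Z\succeq0$ with
\[
\bar P(y)=\begin{pmatrix}\Id\\ \chi(y)\Id/\sqrt2\end{pmatrix}^{\!\top}Z\begin{pmatrix}\Id\\ \chi(y)\Id/\sqrt2\end{pmatrix}
\qquad\text{and}\qquad\Tr Z^p\le\tfrac12\big(\Tr P_0^p+\Tr P_1^p\big).
\]
\end{lemma}

\begin{proof}
Let $A=(P_0+P_1)/2$. Then $\bar P(1)=P_1$ and $\bar P(0)=(1-\kappa)A+\kappa P_0$, where $\kappa=\gamma/(1-\gamma)$. Expectations below are over $y$, which equals $1$ with probability $\gamma$.

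Write $\bar P(y)^{1/2}=U+\chi(y)V$ with $U,V$ symmetric. Then $U^2+V^2=\E\bar P(y)=A$. Let $W=(U\ \ \sqrt2\,V)$ and $Z=W^\top W$. This gives the stated identity. The nonzero eigenvalues of $Z$ are those of $WW^\top=A+V^2$, and $A+V^2\preceq2A$. By the two facts above,
\begin{equation}\label{eq:step1}
\Tr Z^p\le\Tr A^p+p\Tr\big((A+V^2)^{p-1}V^2\big)\le\Tr A^p+4\Tr(A^{p-1}V^2).
\end{equation}

Define $\Br(X)=\Tr X^p-\Tr A^p-p\Tr(A^{p-1}(X-A))$. We claim that for every $X\succeq0$,
\begin{equation}\label{eq:klein}
\Tr\big(A^{p-1}(X^{1/2}-A^{1/2})^2\big)\le q\Br(X).
\end{equation}
Expand both sides in eigenbases of $A$ and $X$. Each becomes a sum over pairs of eigenvalues $(a,x)$, weighted by the squared inner product of the two eigenvectors. So it suffices to prove
\[
a^{p-1}(\sqrt x-\sqrt a)^2\le q\big(x^p-a^p-pa^{p-1}(x-a)\big)\qquad(a,x\ge0).
\]
By homogeneity and continuity take $a=1$ and $x>0$. From $x^p\ge x+(p-1)x\ln x$ and $x\ln x\ge2x-2\sqrt x$ we get
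\[
x^p-1-p(x-1)\ge(p-1)(x\ln x-x+1)\ge(p-1)(\sqrt x-1)^2.
\]
This proves \eqref{eq:klein}.

Now $\E(\bar P(y)^{1/2}-A^{1/2})^2=(U-A^{1/2})^2+V^2\succeq V^2$. Also $\Br$ is convex and $\Br(A)=0$. Hence
\[
\Tr(A^{p-1}V^2)\le q\E\Br(\bar P(y))\le q\gamma\big(\Br(P_1)+\Br(P_0)\big)=\tfrac18\big(\Tr P_0^p+\Tr P_1^p-2\Tr A^p\big).
\]
Substituting into \eqref{eq:step1} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:root}]
Process the pairs one at a time. After $i$ steps we maintain a positive semidefinite function $Z_i(G_{>i})$ of the unprocessed pairs such that
\[
\E[P(G)\mid Y_{\le i},G_{>i}]=\Phi_i^\top Z_i(G_{>i})\Phi_i,\qquad\E\Tr Z_i^p\le\E\Tr P^p.
\]
Here $\Phi_i$ is the block column with blocks $2^{-|\alpha|/2}\chi_\alpha(Y)\Id$, indexed by the sets $\alpha$ of processed pairs. Start with $Z_0=P$. To process pair $i+1$, apply Lemma~\ref{lem:one} to the two values of $Z_i$, separately for each setting of $G_{>i+1}$. Since $\Phi_i$ does not involve pair $i+1$, both properties persist.

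At the end we have a constant matrix $Z\succeq0$ with $\Tr Z^p\le R^p$ and $\E[P\mid Y]=\Phi^\top Z\Phi$. Put $B=Z^{1/2}\Phi$ and $\omega_t=\sum_{|\alpha|=t}\Fr{B_\alpha}^2$. Let $\Pi_t$ project onto the blocks with $|\alpha|=t$. It has rank at most $2^Ln^{2t}$. The exponent conjugate to $p$ is $q+1\ge4\log n$, so H\"older's inequality gives
\[
\omega_t=2^{-t}\Tr(Z\Pi_t)\le2^{-t}R\,(2^Ln^{2t})^{1/(q+1)}\le R\,2^{L-t/2}.
\]
We also have $\sum_t\omega_t=\E\Tr P\le R$.

Let $t_0=8(L+v)$. The terms with $t\le t_0$ contribute at most $Rt_0^v$ to \eqref{eq:moments}. For $t>t_0$ we have $\omega_t\le R2^{-3t/8}$ and $t^v\le t_0^v\exp(vt/t_0)\le t_0^v2^{t/4}$. These terms contribute at most $Rt_0^v\sum_{t>t_0}2^{-t/8}\le Rt_0^v$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\paragraph{Constructing $\pE$.}
Fix an ordering of $K$. The \emph{greedy matching} $M(H)$ of $H\subseteq K$ is found by scanning $H$ in order and keeping each pair disjoint from those already kept. Its endpoints form a vertex cover of $H$. Let
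\[
\cH=\{H\subseteq K:|V(H)|\le4j\}\ \text{ in regime (A)},\qquad
\cH=\{H\subseteq K:|M(H)|\le4j\}\ \text{ in regime (B)}.
\]
With $s$ and $G\sim G(n,1/2)$ independent, define
\[
\pE f=\E_{s,G}\Big[f(s,G)\sum_{H\in\cH}\prod_{e\in H}\beta\sigma_{s_e}\Big].
\]

For $F\subseteq K$, let $\nu_F$ be the following distribution of $(s,Y,G)$. The tuple $s$ is uniform. Each $Y_{s_e}$ with $e\in F$ is $1$ with probability $\gamma+\beta(1-\gamma)$. All other $Y_{uv}$ are $1$ with probability $\gamma$, independently. Finally $G$ is generated from $Y$ as before. Relative to $\nu_\emptyset$, the pair $(s,G)$ has density $\prod_{e\in F}(1+\beta\sigma_{s_e})$, and $(s,Y)$ has density $\prod_{e\in F}\xi_e$, where
\[
\xi_e=1+\beta\sqrt{(1-\gamma)/\gamma}\;\chi(Y_{s_e}),\qquad\E\xi_e^2\le\Theta.
\]
We write $\nu_F(f)$ for expectation under $\nu_F$, and $\E$ for expectation under $\nu_\emptyset$. Let $\bar f(s,Y)=\E[f\mid s,Y]$. Then $\nu_F(f)=\nu_F(\bar f)$ for all $F$, so by inclusion--exclusion
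\begin{equation}\label{eq:Yform}
\pE f=\E\Big[\bar f(s,Y)\sum_{H\in\cH}\prod_{e\in H}(\xi_e-1)\Big].
\end{equation}
We use \eqref{eq:Yform} to define $\pE$ on functions of $(s,Y)$ too.

For a set $\alpha$ of vertex pairs, its \emph{trace} is $\alpha_s=\{e\in K:s_e\in\alpha\}$. Call $\Psi(s,Y)$ \emph{simple} if, for each $s$, every $\alpha$ in the Fourier support of $\Psi(s,\cdot)$ has $\alpha_s\in\cH$. For such a function, the terms $H\notin\cH$ would contribute zero to \eqref{eq:Yform}. Hence
\begin{equation}\label{eq:exact}
\pE\Psi=\nu_K(\Psi)\qquad\text{if $\Psi$ is simple.}
\end{equation}

\begin{proposition}\label{prop:approx}
Let $g$ be a positive form of weight $R$. Let $\lambda$ be either the constant $1$ or $1-Y_{s_e}$ for some $e\in K$. There is a function $g_0(s,Y)\ge0$ such that $\lambda g_0$ is simple and $|\pE[\lambda(\bar g-g_0)]|\le\delta R$.
\end{proposition}

The proposition gives the first two properties. With $\lambda=1$ we get $\pE g\ge\nu_K(g_0)-\delta R\ge-\delta R$. For the second property, take $\lambda=1-Y_{s_e}$. Since $Y_{s_e}=1$ forces $G_{s_e}=1$, we have $\bar g=\lambda\bar g$. Since $\beta=1$, we have $\lambda=0$ almost surely under $\nu_K$. So $\pE[\lambda g_0]=0$ and $|\pE g|\le\delta R$.

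To prove the proposition, write $g=\ip{P(G),Q(s)}$ and take $B$ from Theorem~\ref{thm:root}. Then
\[
\bar g(s,Y)=\Fr{B(Y)Q(s)^{1/2}}^2,\qquad\Fr{B(Y)}^2\le R\quad\text{for every }Y.
\]
Multiplication by $Q(s)^{1/2}$ does not increase the Frobenius norm. We use nothing else about $Q$.

\subsection{Truncating by vertices: regime (A)}

For $T\subseteq[k]$, let
\[
b_T(s,Y)=\sum_{\alpha:\,V(\alpha_s)=T}B_\alpha\chi_\alpha(Y)\,Q(s)^{1/2},\qquad\|b_T\|^2=\E\Fr{b_T}^2.
\]
Define $g_0=\Fr{\sum_{|T|\le j}b_T}^2$. The traces occurring in $\lambda g_0$ touch at most $2j+2\le4j$ positions, so $\lambda g_0$ is simple.

Let $|T|=v\ge1$. If $V(\alpha_s)=T$, then $s_a\in V(\alpha)$ for every $a\in T$. For fixed $\alpha$ this has probability at most $(2|\alpha|/n)^v$. Parseval's identity, \eqref{eq:moments} and $L+v\le2Lv$ give $\|b_T\|^2\le2R(32Lv/n)^v$. Therefore
\[
a_v:=\sum_{|T|=v}3^v\|b_T\|\le\sqrt{2R}\binom kv\Big(17\sqrt{Lv/n}\Big)^v\le\sqrt{2R}\Big(47k\sqrt{L/n}\Big)^v\le\sqrt{2R}\;n^{-0.4\e v}.
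\]
Also $a_0\le\sqrt R$.

Suppose a function $\Psi(s,Y)$ depends on the pairs inside $S$ only through the positions in a set $U$. Then only $H$ with $V(H)\subseteq U$ contribute to \eqref{eq:Yform}. For each $U'\subseteq U$,
\[
\sum_{H:\,V(H)=U'}\ \prod_{e\in H}(\xi_e-1)=\sum_{U''\subseteq U'}(-1)^{|U'\setminus U''|}\prod_{e\in\binom{U''}2}\xi_e.
\]
Only sets with $|U'|\le4j$ occur. Since $0\le\xi_e\le1/\gamma\le\Theta$, each product on the right is at most $\Theta^{8j^2}=\Delta^{2j}$. There are at most $3^{|U|}$ pairs $(U',U'')$, so
\[
|\pE\Psi|\le3^{|U|}\Delta^{2j}\E|\Psi|.
\]
Now $\lambda(\bar g-g_0)$ is the sum of the functions $\lambda\Tr(b_T^\top b_{T'})$ over pairs with $\max(|T|,|T'|)>j$. Each has the above form with $|U|\le|T|+|T'|+2$. By Cauchy--Schwarz,
\[
|\pE[\lambda(\bar g-g_0)]|\le18\,\Delta^{2j}\Big(\sum_{v\ge0}a_v\Big)\Big(\sum_{v>j}a_v\Big)\le144\,R\,n^{\e j/50-0.4\e j}\le\delta R.\qquad\qed
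\]

\subsection{Truncating by matchings: regime (B)}

Here a monomial may touch every vertex, so the previous argument fails. We use instead that a monomial rarely contains a large matching inside $S$.

\paragraph{$\pE$ is a short combination of true distributions.}
For a matching $M\subseteq K$, let $\Bl(M)$ be the set of pairs outside $M$ that meet an earlier pair of $M$. Following the scan shows that $M(H)=M$ if and only if $M\subseteq H\subseteq M\cup\Bl(M)$. Hence
\[
\sum_{H\in\cH}\prod_{e\in H}(\xi_e-1)=\sum_{|M|\le4j}\ \prod_{e\in M}(\xi_e-1)\prod_{e\in\Bl(M)}\xi_e.
\]
Call $F\subseteq K$ \emph{thin} if it has a vertex cover of size at most $8j$. Expanding the first product writes $\pE$ as a sum of terms $\pm\nu_F$ with $F$ thin. The number of terms is at most $\sum_{i\le4j}k^{2i}/i!\le3k^{8j}$. So
\begin{equation}\label{eq:short}
|\pE\Psi|\le3k^{8j}\max_{F\text{ thin}}\nu_F(|\Psi|).
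\end{equation}

\paragraph{The approximation.}
Let
\[
B^{\mathrm{low}}(s,Y)=\sum_{\alpha:\,|M(\alpha_s)|<j}B_\alpha\chi_\alpha(Y),\qquad g_0=\Fr{B^{\mathrm{low}}Q(s)^{1/2}}^2.
\]
Each trace in $B^{\mathrm{low}}$ has a vertex cover of size at most $2j-2$. So each trace in $\lambda g_0$ has one of size at most $4j-3$, and lies in $\cH$. Thus $\lambda g_0$ is simple. If $2j>k$, then $B^{\mathrm{low}}=B$ and we are done. Assume $2j\le k$.

For $O\subseteq K$, let $\mathsf E_O$ average the variables $Y_{s_e}$, $e\in O$, over their distribution under $\nu_\emptyset$. Let $\mathsf D_M=\prod_{e\in M}(1-\mathsf E_{\{e\}})$. The operator $\mathsf E_O$ keeps the Fourier terms whose trace avoids $O$, and $\mathsf D_M$ keeps those whose trace contains $M$.

For a matching $M$ of size $j$, let $O(M)$ be the set of pairs outside $M\cup\Bl(M)$ that precede the last pair of $M$. The first $j$ pairs of $M(H)$ form $M$ exactly when $H$ contains $M$ and avoids $O(M)$. Therefore
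\begin{equation}\label{eq:remainder}
B-B^{\mathrm{low}}=\sum_{|M|=j}\mathsf E_{O(M)}\mathsf D_MB.
\end{equation}

\begin{lemma}\label{lem:deriv}
For every matching $M$ of size $j$ and every thin $F$,
\[
\nu_F\big(\Fr{\mathsf D_MB}^2\big)\le2R\,\big(46\,\Delta^2n^{-\e/2}\big)^j.
\]
\end{lemma}

\begin{proof}
Let $\Psi=\Fr{\mathsf D_MB}^2$. The operator $\mathsf D_M$ is a signed sum of $2^j$ averages, so $\Psi\le4^jR$ everywhere. For fixed $\alpha$, revealing the pairs of $M$ one at a time gives $\Pr_s[M\subseteq\alpha_s]\le(8|\alpha|/n^2)^j$. By Parseval's identity, \eqref{eq:moments} and $j\le L$,
\[
\E\Psi\le2R\,(128L/n^2)^j=2R\,(512\,n^{-\e})^j.
\]

The function $\Psi$ depends only on $Y$ and on the entries of $s$ at the positions $V(M)$. Let $\rho$ be the density of these variables under $\nu_F$, relative to $\nu_\emptyset$. Let $s,s'$ be uniform tuples that agree on $V(M)$ and are otherwise conditionally independent, with underlying sets $S,S'$. Then
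\[
\E\rho^2\le\E_{s,s'}\Theta^{|s(F)\cap s'(F)|},\qquad\text{where }s(F)=\{s_e:e\in F\}.
\]
Since $F$ is thin, $s(F)$ has at most $8j|S\cap S'|$ pairs inside $S\cap S'$. Also $\Theta^{8j}=\Delta^2$ and $\Pr[|S\cap S'|\ge2j+i]\le(2k^2/n)^i$. So
\[
\E\rho^2\le\Delta^{4j}\sum_{i\ge0}(2k^2\Delta^2/n)^i\le2\Delta^{4j}.
\]
By Cauchy--Schwarz, $\nu_F(\Psi)\le(\E\rho^2\cdot\max\Psi\cdot\E\Psi)^{1/2}$, which gives the claim.
\end{proof}

Let $F$ be thin. The function $\mathsf E_O\mathsf D_MB$ does not depend on the variables in $O$. Under $\nu_{F\setminus O}$, the operator $\mathsf E_O$ is a conditional expectation. By Jensen's inequality,
\[
\nu_F\big(\Fr{\mathsf E_O\mathsf D_MB}^2\big)\le\nu_{F\setminus O}\big(\Fr{\mathsf D_MB}^2\big),
\]
and $F\setminus O$ is thin. Put $z=\Fr{B-B^{\mathrm{low}}}$. There are at most $(k^2/2)^j$ terms in \eqref{eq:remainder}, so Lemma~\ref{lem:deriv} and the triangle inequality give
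\[
\nu_F(z^2)^{1/2}\le\sqrt{2R}\;\theta^j,\qquad\theta=4k^2\Delta\,n^{-\e/4}\le1.
\]
Since $|\bar g-g_0|\le z(2\sqrt R+z)$, we get $\nu_F(|\bar g-g_0|)\le5R\theta^j$. Finally \eqref{eq:short} and $0\le\lambda\le1$ give
\[
|\pE[\lambda(\bar g-g_0)]|\le15R\,\big(4k^{10}\Delta\,n^{-\e/4}\big)^j\le15R\,\big(4n^{-0.073\e}\big)^j\le\delta R.\qquad\qed
\]

\subsection{Calibration}

Let $\Lambda(s,G)=\sum_{H\in\cH}\prod_{e'\in H}\beta\sigma_{s_{e'}}$. Put $W_0(G)=\E_s\Lambda$ and $W_1(G)=\E_s[\sigma_{s_e}\Lambda]$. Then
\[
\pE h=\E[hW_0],\qquad\pE[h\sigma_{s_e}]=\E[hW_1],\qquad\E W_0=1,\qquad\E W_1=\beta.
\]
By Cauchy--Schwarz it suffices to show that $W_0$ and $W_1$ have variance at most $\eta^2$.

In both $\Lambda$ and $\sigma_{s_e}\Lambda$, the coefficient of $\prod_{e'\in H}\sigma_{s_{e'}}$ lies in $[0,\beta^{|H|-1}]$. It vanishes unless $H$ has a vertex cover of size at most $8j+1\le12j$. Let $\Gamma$ be a nonempty set of vertex pairs with $|V(\Gamma)|=v$. Since $\Pr[V(\Gamma)\subseteq S]\le(k/n)^v$, the Fourier coefficient of $W_0$ or $W_1$ at $\Gamma$ is at most $\beta^{|\Gamma|-1}(k/n)^v$. It too vanishes unless $\Gamma$ has such a cover.

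For a given set $V(\Gamma)$ there are at most $2^v$ choices of the cover, and then at most $12jv$ available pairs. So the sum of $\beta^{2|\Gamma|}$ over these $\Gamma$ is at most $2^v(1+\beta^2)^{12jv}\le(2\Delta^3)^v$. Each variance is therefore at most
\[
\beta^{-2}\sum_{v\ge2}n^v(k/n)^{2v}(2\Delta^3)^v\le8\beta^{-2}\Delta^6k^4/n^2\le\eta^2.
\]
This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Applications to Classical Refutation Problems}\label{sec:apps}

Throughout this section $G\sim G(n,1/2)$ and $\tau=\beta\binom k2-1$. The $o(1)$ terms depend only on $n$ and $\e$.

\subsection{Relaxations and branch-and-bound}

\begin{theorem}\label{thm:cert}
In either regime, let $\cQ$ be a library of at most $2^\ell+1$ maps. With probability $1-o(1)$, there is no certificate that $\val_G\le\tau$ of size at most $n^{c_0d}$.
\end{theorem}

\begin{proof}
Discard all maps of order greater than $n^{c_0d}$. Rescale the others by Lemma~\ref{lem:rescale}, which does not depend on $G$, and let $Q$ be their direct sum. Then $0\preceq Q\preceq\Id$, and by \eqref{eq:params} the order of $Q$ is at most $2^L$.

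Let $h(G)$ be the indicator that a certificate of the stated size exists. The terms of a certificate are nonnegative and sum to $\tau-\val_G(S)\le k^2$, so each is at most $k^2$ for every $S$. By Lemma~\ref{lem:rescale},
\[
g(s,G)=h(G)\,\big(\tau-\val_G(S)\big)
\]
is a positive form of weight $R=k^2n^{c_0d}$, where we take $P(G)=0$ if $h(G)=0$. Thus $\pE g\ge-\delta R=-o(1)$.

In regime (B), calibration and $\val_G(S)=\sum_{e\in K}\sigma_{s_e}$ give
\[
-\pE g\ge\binom k2(\beta\E h-\eta)-\tau\E h-|\tau|\eta\ge\E h-k^2\eta.
\]
So $\E h=o(1)$.

In regime (A) we have $h=2\sum_{e\in K}h\,(1-G_{s_e})-g$. Each function
\[
h\,(1-G_{s_e})=\sum_{u<v}h\,(1-G_{uv})\cdot\one[s_e=\{u,v\}]
\]
is a positive form of weight $n^2$, with diagonal matrices, and it vanishes when $s_e$ is an edge. Hence $\E h-\eta\le\pE h\le k^2n^2\delta+\delta R=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:clique} and \ref{thm:dense}]
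Take the library consisting of the constant $1$ and the maps $S\mapsto A_i(y(S))$. If the relaxation has value at most $\tau$, Lemma~\ref{lem:dual} gives a certificate of size at most $(m+1)r$. Apply Theorem~\ref{thm:cert}. For Theorem~\ref{thm:clique}, use $\beta=1$ and $d\ge\log n/\log(1+\log n)$. For Theorem~\ref{thm:dense}, use regime (B) and $d\ge(\ln2)/\beta^2$.
\end{proof}

A \emph{leaf} is a family $\cC$ of $k$-sets together with a relaxation of $\cC$. We write its constraints as a single block-diagonal inequality $A(y)\succeq0$. The \emph{size} of the leaf is one more than the order of $A$. A \emph{branch-and-bound proof} that $\val_G\le\tau$ is a set of leaves whose families partition the $k$-sets and whose relaxations all have value at most $\tau$ on $G$.

\begin{corollary}
In either regime, fix any list of at most $2^\ell$ leaves. With probability $1-o(1)$, every branch-and-bound proof that $\val_G\le\tau$ using leaves from the list has total size greater than $n^{c_0d}$.
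\end{corollary}

\begin{proof}
For each leaf, put into the library the map equal to $1\oplus A(y(S))$ on $\cC$ and to zero elsewhere. Apply Lemma~\ref{lem:dual} to each leaf of the proof and add the resulting identities. This gives a certificate whose size is the total size of the leaves.
\end{proof}

\subsection{SoS proofs of unbounded degree}

The usual SoS formulation of clique has the constraints $x_ux_v=0$ for non-edges, and a proof may multiply them by arbitrary polynomials. Here we need a bound on the coefficients, as does the main theorem of \cite{HKP17}.

Let $x$ be the indicator vector of $S$. Let $\cD$ be a set of at least two functions from $k$-sets to $[-1,1]$. A \emph{refutation over $\cD$ of width $w$ and degree $t$} is an identity, valid on all $k$-sets,
\begin{equation}\label{eq:sos}
-1=\sum_i\Big(\sum_{a\le w}m_{ia}\,p_{ia}(x)\Big)^2+\sum_{uv:\,G_{uv}=0}x_ux_v\sum_am_{uv,a}\,p_{uv,a}(x).
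\end{equation}
Each $m$ lies in $\cD$, and each $p$ is a multilinear polynomial of degree at most $t$. Its \emph{mass} is
\[
\sum_i\Big(\sum_a\|p_{ia}\|_1\Big)^2+\sum_{uv,a}\|p_{uv,a}\|_1,
\]
where $\|p\|_1$ is the sum of the absolute values of the coefficients. Axioms that hold on all $k$-sets, such as $x_v^2=x_v$ and $\sum_vx_v=k$, are available for free.

\begin{theorem}
Let $k\le n^{\e/60}$, $\beta=1$, $t\le c_0d$ and $|\cD|^w\le2^{n^{2-\e}}$. With probability $1-o(1)$, there is no refutation over $\cD$ of width $w$, degree $t$ and mass at most $n^{c_0d}$.
\end{theorem}

\begin{proof}
Work in regime (B). Let $h(G)$ be the indicator that such a refutation exists. Choose one for each $G$ with $h(G)=1$, and multiply \eqref{eq:sos} by $h$.

For each tuple $(m_1,\dots,m_w)\in\cD^w$, let $\phi(S)$ be the vector with entries
\[
\frac{m_a(S)\,x_T}{\sqrt{w(k+1)^t}}\qquad(a\le w,\ |T|\le t),\qquad\text{where }x_T=\prod_{v\in T}x_v.
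\]
It has norm at most $1$. The direct sum of the matrices $\phi\phi^\top$ over all tuples has order at most $2^\ell w(n+1)^t\le2^L$. So the first sum in \eqref{eq:sos} becomes a positive form $g$ of weight $w(k+1)^tn^{c_0d}\le n^{2c_0d+2}$.

In the second sum, write $x_ux_v=\sum_{e\in K}\one[s_e=\{u,v\}]$, and split each term $\pm m\,x_T$ into its positive and negative parts. The sum becomes $\sum_{e\in K}(g_e^+-g_e^-)$. Each $g_e^\pm$ is a nonnegative combination of the functions $\one[s_e=\{u,v\}]\max(\pm m\,x_T,0)$, of which there are at most $2n^2|\cD|(n+1)^t\le2^L$. So it is a positive form of weight $n^{c_0d}$. It vanishes when $s_e$ is an edge.

Thus $h=-g-\sum_e(g_e^+-g_e^-)$, and Theorem~\ref{thm:main} gives
\[
\E h\le\eta+\delta n^{2c_0d+2}+k^2\delta n^{c_0d}=o(1).\qedhere
\]
\end{proof}

Taking $\cD$ to be the $3^n$ monomials in the literals $x_v$ and $1-x_v$ gives the second part of Theorem~\ref{thm:informal}. One may equally take all parities, or all Boolean circuits of size $n^{1.9}$ with a smaller width.

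\appendix

\section{Bounding the weight of a certificate}\label{app:weight}

\begin{lemma}\label{lem:dual}
Suppose a relaxation of $\cC$ has value at most $\tau$ on $G$. Put $A_0=1$. There are a set $I\subseteq\{0,\dots,N\}$ with $|I|\le m+1$ and matrices $P_i\succeq0$ such that
\[
\tau-\val_G(S)=\sum_{i\in I}\ip{P_i,A_i(y(S))}\qquad\text{for all }S\in\cC.
\]
\end{lemma}

\begin{proof}
Restrict the program to the affine hull of the points $y(S)$. This cannot increase its value. Let $\bar y$ be the average of these points. A vector in the kernel of $A_i(\bar y)$ is in the kernel of every $A_i(y(S))$, and hence of $A_i(y)$ throughout the affine hull. So we may restrict $A_i$ to the range of $A_i(\bar y)$, after which $\bar y$ is strictly feasible.

Strong duality now gives the identity with $I=\{0,\dots,N\}$, as an identity of affine functions on the hull. These functions form a space of dimension at most $m+1$. Carath\'eodory's theorem for cones reduces the number of terms to $m+1$.
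\end{proof}

\begin{lemma}\label{lem:rescale}
Let $Q$ map $k$-sets to positive semidefinite matrices of order $r$. There is a map $Q'$ of order at most $r$, with $0\preceq Q'\preceq\Id$, that has the following property. For every $P\succeq0$ there is $P'\succeq0$ with $\ip{P',Q'(S)}=\ip{P,Q(S)}$ for all $S$ and
\[
\Tr P'\le r\max_S\ip{P,Q(S)}.
\]
\end{lemma}

\begin{proof}
Assume $Q$ is not identically zero. Compress $Q$ and $P$ to the span of the ranges of the $Q(S)$, and let $r'\le r$ be its dimension. Let $\bar Q$ maximize the determinant over the convex hull of the $Q(S)$. It is positive definite. Differentiating $\ln\det$ in the direction of $Q(S)$ gives $\Tr(\bar Q^{-1}Q(S))\le r'$. Take
\[
Q'=\bar Q^{-1/2}Q\bar Q^{-1/2}/r',\qquad P'=r'\bar Q^{1/2}P\bar Q^{1/2}.
\]
Then $\Tr Q'(S)\le1$, the inner products agree, and $\Tr P'=r'\ip{P,\bar Q}\le r\max_S\ip{P,Q(S)}$.
\end{proof}

\section{Upper bounds on the constraints and the dimension}\label{app:upper}

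\begin{proposition}
Let $k\ge8\log n$. There is a linear relaxation with $O(n^2)$ variables and $2^{O(n^2\log^2n/k^2)}$ constraints whose value is at most $\binom k2-2$ with high probability.
\end{proposition}

\begin{proof}
Use variables $y_v=\one[v\in S]$ and $y_{uv}=\one[\{u,v\}\subseteq S]$, with the constraints $y\ge0$, $\sum y_v=k$ and $\sum y_{uv}=\binom k2$. Partition $[n]$ into at most $k/(4\log n)$ parts of size at most $\lceil8n\log n/k\rceil$. For each part $W$ and each graph $\Gamma$ on $W$, with clique number $\omega(\Gamma)$, add the constraint
\[
\sum_{\text{non-edges }uv\text{ of }\Gamma}y_{uv}\ \ge\ \sum_{v\in W}y_v-\omega(\Gamma).
\]
It is valid because deleting one endpoint of each non-edge from $S\cap W$ leaves a clique of $\Gamma$.

With high probability $\omega(G)\le2\log n$. Summing the constraints for $\Gamma=G[W]$ shows that the non-edges of $G$ carry total weight at least $k/2\ge1$. The objective is $\binom k2$ minus twice this weight.
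\end{proof}

\begin{proposition}
Suppose $t=\lceil32\ln n/\beta^2\rceil+1\le k$. There is a linear relaxation with $O(n^t)$ variables and constraints whose value is at most $\frac\beta2\binom k2$ with high probability.
\end{proposition}

\begin{proof}
For each $t$-set $T$ use a variable $y_T=\one[T\subseteq S]$, with the constraints $y\ge0$ and $\sum_Ty_T=\binom kt$. The objective is $\sum_Ty_T\val_G(T)/\binom{k-2}{t-2}$. By Hoeffding's inequality and a union bound, with high probability $\val_G(T)\le\frac\beta2\binom t2$ for all $T$. The value is then at most $\frac\beta2\binom t2\binom kt/\binom{k-2}{t-2}=\frac\beta2\binom k2$.
\end{proof}

\end{document}
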